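\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}\newcommand{\Pb}{\mathbb P}\newcommand{\Ind}{\mathbb I}
\newcommand{\X}{\mathbf X}\newcommand{\M}{\mathbf M}\newcommand{\W}{\mathbf W}
\newcommand{\A}{\mathbf A}\newcommand{\B}{\mathbf B}\newcommand{\G}{\mathbf G}
\newcommand{\HH}{\mathbf H}\newcommand{\I}{\mathbf I}\newcommand{\PP}{\mathbf P}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title[Optimal bounds for minimal singular values]{Optimal bounds for minimal singular values of random matrices with correlated entries}
\author{Claude}
\date{Autonomous unpublished manuscript}

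\begin{abstract}
Let $\X$ be a real random $n\times n$ matrix with independent pairs $(X_{jk},X_{kj})$ of correlation $\rho$, $|\rho|<1$. The entries have mean zero, variance one and uniformly integrable squares, and need not be identically distributed. For every real non-random $\M$ of Frobenius norm $O(n)$ we prove the optimal bound
\[\Pb(s_n(\X+\M)\le\eps n^{-1/2})\le C\eps+Ce^{-cn}.\]
The same holds if $\X$ and $\M$ are symmetric. This extends the theorem of Campos, Jenssen, Michelen and Sahasrabudhe to shifted, inhomogeneous and heavy-tailed matrices. For complex shifts of polynomial norm we show that $\Pb(s_n(\X+\M)\le n^{-B})\le Cn^{-A}$ for every $A$, with an explicit $B$.
\end{abstract}
\maketitle

\section{Introduction}
Let $\X=(X_{jk})$ be a real random $n\times n$ matrix, let $\M$ be non-random, and let $s_n(\W)$ be the least singular value of $\W=\X+\M$. We write $\|\M\|$ for the operator norm and $\|\M\|_2$ for the Frobenius norm. Following G\"otze, Naumov and Tikhomirov \cite{GNT}, we consider the conditions {\bf(C0)}:\\
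a) the pairs $(X_{jk},X_{kj})$, $j<k$, and the diagonal entries are mutually independent;\\
b) $\E X_{jk}=0$ and $\E X_{jk}^2=1$;\\
c) $\E X_{jk}X_{kj}=\rho$ for $j<k$;\\
and the condition {\bf(UI)}: $\sup_{n,j,k}\E X_{jk}^2\Ind\{|X_{jk}|>t\}\to0$ as $t\to\infty$.

The main theorem of \cite{GNT} states that, if $\|\M\|\le Kn^Q$, then $\Pb(s_n(\W)\le n^{-B})\le Cn^{-A}$ for \emph{some} $A,B>0$. Our main result determines the right scale and the right probability.

\begin{theorem}\label{main}
Assume {\bf(C0)} and {\bf(UI)}, and let $\M$ be real with $\|\M\|_2\le Kn$. Suppose that $|\rho|<1$, or that $\rho=1$ and $\M=\M^T$. Then for all $\eps\ge0$
\begin{equation}\label{opt}
\Pb(s_n(\X+\M)\le\eps n^{-1/2})\le C\eps+Ce^{-cn},
\end{equation}
where $C,c>0$ depend only on $K$, $\rho$ and the rate in {\bf(UI)}.
\end{theorem}

\begin{remark}
Every real shift with $\|\M\|\le K\sqrt n$ is allowed. The first term in \eqref{opt} is attained by Gaussian matrices \cite{Ed}. The second is attained by sign matrices, where two rows may coincide. For $\|\M\|\le n^Q$ with $Q>1$, the bound \eqref{opt} is false even for independent entries \cite{TV,JSS}.
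\end{remark}

Moments play only a minor role in the proof. In the \emph{elliptic case} put $r=2$ and $Z_{jk}=(W_{jk},W_{kj})$. In the \emph{symmetric case}, where $\W=\W^T$, put $r=1$ and $Z_{jk}=W_{jk}$. We say that a real matrix $\W$ satisfies {\bf(AC)} with constant $K\ge2$ if the $Z_{jk}$, $j<k$, are independent, the diagonal is independent of them, and
\[\E\langle\theta,\widetilde Z_{jk}\rangle^2\Ind\{|\widetilde Z_{jk}|\le K\}\ge|\theta|^2/K\qquad(\theta\in\R^r,\ j\ne k).\]
Here $\widetilde Z_{jk}$ is the difference of two independent copies of $Z_{jk}$. The condition is invariant under shifts (symmetric ones if $r=1$), and the law of the diagonal is arbitrary. Introduce the event
\[\mathcal E(\W)=\{\det(\I+\W^T\W/(Tn))\le e^{\kappa n}\}.\]

\begin{theorem}\label{gen}
Assume {\bf(AC)}. There is $\kappa=\kappa(K)>0$ such that, for all $T\ge1$ and $\eps\ge0$,
\[\Pb(s_n(\W)\le\eps n^{-1/2},\ \mathcal E(\W))\le C\eps+Ce^{-cn},\]
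where $C,c>0$ depend only on $K$ and $T$.
\end{theorem}

For large or complex shifts we prove the following.

\begin{theorem}\label{large}
Let $\X$ satisfy {\bf(AC)} and let $\M$ be complex, with $\M=\M^T$ in the symmetric case. If $L\ge n$, $k\ge1$ and $k\log L\le n^{1/100}$, then
\[\Pb(s_n(\X+\M)\le L^{-C_0k},\ \|\X+\M\|\le L)\le C(K)n^{-k},\]
where $C_0$ is an absolute constant.
\end{theorem}

In particular, for $|\rho|<1$ the theorem of \cite{GNT} holds with \emph{every} exponent $A$; see Corollary \ref{poly}.

For independent entries, \eqref{opt} is due to Rudelson and Vershynin \cite{RV} in the subgaussian case, to Rebrova and Tikhomirov \cite{RT} for finite variance, and to Livshyts, Tikhomirov and Vershynin \cite{LTV} for inhomogeneous matrices. Jain, Sah and Sawhney \cite{JSS} allowed larger shifts for i.i.d.\ subgaussian entries. Analogues of Theorem \ref{large} for i.i.d.\ entries are in \cite{TV,Jain}.

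For symmetric matrices, after work of Nguyen \cite{Ng}, Vershynin \cite{V} and others, Campos, Jenssen, Michelen and Sahasrabudhe \cite{CJMS1,CJMS2} proved \eqref{opt} for i.i.d.\ subgaussian entries and $\M=0$. This is the closest earlier result. Liang, Yu and Yu \cite{LYY} recently obtained an exponential bound for exact singularity, $\eps=0$, for symmetric matrices with very general independent entries.

For general correlated pairs the earlier bounds known to us are polynomial. Nguyen and O'Rourke \cite{NO} obtained every exponent $A$ for i.i.d.\ pairs. Campbell and O'Rourke \cite{CO} treated heavy tails, with a fixed exponent.

We do not prove \eqref{opt} for complex shifts. Nor do we treat $\rho=-1$, or $\rho=1$ with a non-symmetric shift. These two cases are formally included in the statement in \cite{GNT}, whose proof uses $1-\rho^2>0$. Theorem \ref{gen} has no analogue for $\rho=-1$, since skew-symmetric matrices of odd order are singular.

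We use compressible vectors and least common denominators in the spirit of \cite{RV,LTV}, averaging over a random vector as in \cite{Tik}, and decoupling \cite{G,V}. From \cite{CJMS1,CJMS2} we take the comparison with a lazy off-diagonal block, the idea of a conditioned Littlewood--Offord estimate, and the final bootstrap. There are two main new steps. Lemma \ref{first} is a short first moment estimate for a determinant, which replaces the second moment argument of \cite{CJMS1} and applies to correlated pairs. Lemma \ref{strong} is a small ball estimate for quadratic forms which needs no local law, and therefore allows shifts and heavy tails.

Below, $|x|$ is the Euclidean norm, $\circ$ is the coordinatewise product, $g$ is a standard Gaussian vector and $\gamma$ is its law. Constants $C,c>0$ depend only on $K$, $T$ and the fixed parameters of the statement at hand. We may assume that $n$ is large.

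\section{Proof of the main result}
We prove Theorem \ref{gen} first. Condition on the diagonal. For all but countably many $x\in\R$, all principal submatrices of $\W+x\I$ are a.s.\ invertible. Our bounds are uniform in the diagonal. Letting $x\to0$ and halving $\kappa$, we may therefore assume this invertibility for $x=0$.

\subsection{Comparison and compressible vectors}
For $j<k$ let $H_{jk}$ equal $\widetilde Z_{jk}\Ind\{|\widetilde Z_{jk}|\le K\}$ or $0$, with probability $1/2$ each, independently. Let $H_{kj}$ be $H_{jk}$ with its coordinates reversed, and let $H_{jj}=0$. Put $\psi_{jk}(\theta)=\E(1-\cos\langle\theta,H_{jk}\rangle)$. Since $|\E e^{i\langle\theta,Z_{jk}\rangle}|^2\le1-2\psi_{jk}(\theta)$, we have $\psi_{jk}\le1/2$ and
\begin{equation}\label{cf}
|\E e^{i\langle\theta,Z_{jk}\rangle}|\le1-\psi_{jk}(\theta)=\E e^{i\langle\theta,H_{jk}\rangle}.
\end{equation}
For $j\ne k$, condition {\bf(AC)} gives
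\begin{equation}\label{psi}
\psi_{jk}(\theta)\le K^2|\theta|^2,\qquad
\psi_{jk}(\theta)\ge c|\theta|^2\ \ (|\theta|\le1/K),\qquad
\Pb(|H_{jk}^l|\ge c)\ge c,
\end{equation}
where $l\le r$ labels the coordinates. The square root of a sum of functions of the form $\psi_{jk}$ or $\sin^2\langle p,\cdot\rangle$ obeys the triangle inequality. In particular, $\psi(\theta+\theta')\ge\psi(\theta)/2-\psi(\theta')$ for any such function. We also use the elementary bound
\begin{equation}\label{shift}
\gamma(U+x)\ge e^{-|x|^2/2}\gamma(U)\qquad\text{if }U=-U.
\end{equation}

Let $Y\in(\R^r)^n$ have rows $Y_i$ and columns $y^l$. Put $\mathcal WY=(\W y^1,\W^Ty^2)$ if $r=2$, and $\mathcal WY=\W y^1$ if $r=1$. Thus $(\mathcal WY)_j=\sum_kZ_{jk}\circ Y_k$.

\begin{lemma}\label{comp}
For every partition $[n]=I\cup J$, every $\eta>0$ and all non-random $Y,y,b$,
\begin{align}
\E e^{-|\mathcal WY-b|^2/2\eta^2}&\le\E\prod_{j\in J}e^{-|\sum_{i\in I}H_{ji}\circ Y_i|^2/2\eta^2}\prod_{i\in I}e^{-|\sum_{j\in J}H_{ij}\circ Y_j|^2/2\eta^2},\label{c1}\\
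\E e^{-|\W y-b|^2/2\eta^2}&\le\prod_{j\in J}\E e^{-|\sum_{i\in I}H^1_{ji}y_i|^2/2\eta^2}.\label{c2}
\end{align}
In \eqref{c2} the vectors $y,b$ may be complex.
\end{lemma}
\begin{proof}
Write $e^{-|x|^2/2\eta^2}=\E e^{i\langle g,x\rangle/\eta}$. For fixed $g$ the expectation factorizes over the pairs $\{j,k\}$. Use \eqref{cf} for the pairs meeting both $I$ and $J$, bound the other factors by one in modulus, and average over $g$. For \eqref{c2}, first discard the rows in $I$, and identify $\C$ with $\R^2$.
\end{proof}

Take $\kappa\le1$. The event $\mathcal E(\W)$ is invariant under transposition. On this event $\|\W\|\le\sqrt{Tn}\,e^{\kappa n/2}$, at least $n/2$ singular values of $\W$ are at most $C\sqrt n$, and
\begin{equation}\label{body}
\gamma(\mathcal K(\W))\ge\tfrac34e^{-\kappa n/2},\qquad
\mathcal K(\W):=\{x:|x|\le2\sqrt n,\ |\W x|\le2\sqrt T\,n\}.
\end{equation}
Indeed, a centered Gaussian vector $x$ with covariance $(\I+\W^T\W/(Tn))^{-1}$ has density at most $e^{\kappa n/2}$ with respect to $\gamma$. It satisfies $\E(|x|^2+|\W x|^2/(Tn))=n$, and Markov's inequality gives \eqref{body}.

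\begin{lemma}\label{incomp}
If $\kappa\le\kappa_0(K)$, there is $\delta_0\in(0,1/10)$ with the following property. Fix $b\in\R^n$. On $\mathcal E(\W)$, outside an event of probability $Ce^{-cn}$, every $y$ with $|y|=\sqrt n$ and $\dist(\W y,\R b)\le\sqrt n$ has at least $\delta_0n$ coordinates of modulus at least $\delta_0$.
\end{lemma}
\begin{proof}
Let $|x|\ge\sqrt n/2$, and let $I$ index the $\lceil n/2\rceil$ largest coordinates of $x$. By \eqref{c2} and the Paley--Zygmund inequality, for every $b'$,
\begin{equation}\label{one}
\E e^{-|\W x-b'|^2/2n}\le e^{-c_0n},\qquad c_0=c_0(K)>0.
\end{equation}
A vector $y$ violating the conclusion has the form $y_0+y_1$, where $|y_1|\le2\delta_0\sqrt n$ and $y_0$ belongs to a fixed net $\mathcal N$ of sparse vectors, $|\mathcal N|\le(C/\delta_0)^{2\delta_0n}$. Moreover, $|\W y-b'|\le2\sqrt n$ for some $b'$ in a fixed net $\mathcal M\subset\R b$ with $|\mathcal M|\le C\sqrt ne^{\kappa n/2}$.

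Put $x=y_0+\sqrt{\delta_0}\,g$. By \eqref{shift} and \eqref{body}, the probability that $x\in y+\sqrt{\delta_0}\,\mathcal K(\W)$ is at least $\frac34e^{-(\kappa/2+2\delta_0)n}$. For such $x$ and small $\delta_0$ we have $|x|\ge\sqrt n/2$ and $|\W x-b'|^2/2n\le4+4T\delta_0n$. By \eqref{one} and Fubini's theorem, the probability of a violation is at most
\[C|\mathcal N||\mathcal M|e^{(\kappa/2+6T\delta_0-c_0)n}.\]
Take $\kappa_0=\min(1,c_0/4)$, and then take $\delta_0$ small.
\end{proof}

\subsection{Absence of arithmetic structure}
From now on $\kappa\le\kappa_0$. For a partition $[n]=I\cup J$ with $|I|=d=\lfloor n/4\rfloor$ put
\[\Psi_j(s,Y)=\sum_{i\in I}\psi_{ji}(s\circ Y_i),\qquad j\in J,\ s\in\R^r.\]

\begin{lemma}\label{first}
Let $c_1,\alpha\in(0,1)$ and $e^{-c\alpha^2n}\le\eps\le1$. Suppose that $Y_I$ is non-random and
\begin{equation}\label{unstr}
\Psi_j(s,Y)\ge n\min(c_1|s|^2,\alpha)\qquad\text{for all }j\in J,\ |s|\le\alpha/\eps.
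\end{equation}
If $Y_J$ is standard Gaussian and independent of $\W$, then for every $b$
\[\E\exp\big(-|\mathcal WY-b|^2/(2\eps^2n)\big)\le C^n\eps^{rn}.\]
The constants $C,c$ depend only on $K$ and $c_1$, and not on $\alpha$.
\end{lemma}
\begin{proof}
Put $\eta=\eps\sqrt n$ and $w_j=\exp(-|\sum_{i\in I}H_{ji}\circ Y_i|^2/2\eta^2)$. Let $\HH_l=(H^l_{ji})_{j\in J,i\in I}$. Apply \eqref{c1} and integrate over $Y_J$. This replaces the second product in \eqref{c1} by $\prod_l\det(\I+\HH_l^T\HH_l/\eta^2)^{-1/2}$. By the arithmetic--geometric mean inequality, it suffices to prove, for each $l$, that
\begin{equation}\label{det}
\E\det(\I+\HH_l^T\HH_l/\eta^2)^{-r/2}\prod_{j\in J}w_j\le C^n\eps^{rn}.
\end{equation}

Let $h_j$ be the $j$th row of $\HH_l$, and let $\PP$ be a non-random orthogonal projection of rank $k\ge0$ in $\R^I$. We claim that, for some $c_2\in(0,1)$,
\begin{equation}\label{cond}
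\E w_j\Ind\{|\PP h_j|^2\le c_2k\}\le C\eps^re^{-ck}.
\end{equation}
Let $s\sim N(0,\eta^{-2}\I_r)$. Then $\E w_je^{-|\PP h_j|^2/2}=\E f(s)$, where
\[f(s)=\E_H e^{i\sum_m\langle s\circ Y_m,H_{jm}\rangle-|\PP h_j|^2/2}
=\E_g\prod_{m\in I}\big(1-\psi_{jm}(s\circ Y_m+(\PP g)_me_l)\big).\]
The first expression and Lemma \ref{proj} give $f(s)\le Ce^{-ck}$. In the second, use $1-\psi\le e^{-\psi/(4K^2)}$ and the triangle inequality to get
\[0\le f(s)\le e^{-c\Psi_j(s,Y)}\E e^{|\PP g|^2/4}=2^{k/2}e^{-c\Psi_j(s,Y)}.\]
A weighted geometric mean of the two bounds gives $f(s)\le Ce^{-c_2k}e^{-c_2\Psi_j(s,Y)}$ for some $c_2>0$. By \eqref{unstr},
\[\E e^{-c_2\Psi_j(s,Y)}\le\eta^r\int e^{-c_1c_2n|s|^2}ds+e^{-c_2\alpha n}+e^{-\alpha^2n/2}\le C\eps^r.\]
This proves \eqref{cond}. The case $k=0$ reads $\E w_j\le C\eps^r$.

Now expose the independent rows $(H_{ji})_{i\in I}$ one at a time. Let $\PP$ be the projection onto the orthogonal complement of the rows $h_j$ selected so far. Select the next row if $|\PP h_j|^2>c_2\operatorname{rank}\PP$. If $d-k$ rows are selected in all, their Gram determinant shows that
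\[\det(\I+\HH_l^T\HH_l/\eta^2)\ge\prod_{m=k+1}^d\frac{c_2m}{\eps^2n}\ge c^n\eps^{-2(d-k)}.\]
At least $n/2$ rows were rejected, each at a time when $\operatorname{rank}\PP\ge k$. By \eqref{cond} and successive conditioning, each possible set of $d-k$ selected indices contributes to \eqref{det} at most
\[C^n\eps^{r(d-k)}\eps^{r|J|}e^{-ckn/2}\le C^n\eps^{rn}.\]
There are at most $2^n$ such sets, and \eqref{det} follows.
\end{proof}

\begin{lemma}\label{struct}
Fix $\delta\in(0,1/10]$, vectors $b^l\in\R^n$ for $l\le r$, and vectors $p_i\in\R^r$ with $|p_i|\le K$ for $i\le n$. On $\mathcal E(\W)$, outside an event of probability $Ce^{-cn}$, the following holds. Let $|s|\le e^{cn}$, and let $Y$ satisfy
\[|y^l|=\sqrt n,\qquad\dist((\mathcal WY)^l,\R b^l)\le\sqrt n/\max(|s|,2)\qquad(l\le r).\]
Let $|s_m|\ge|s|/2$, and let $S$ be any set of at least $\delta n$ indices with $|p_i^m|\ge\delta$. Then
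\[\Psi_0(s,Y):=\sum_{i\in S}\sin^2\langle p_i,s\circ Y_i\rangle\ge cn\min(|s|^2,1).\]
\end{lemma}
\begin{proof}
Since $\Psi_0(ks,Y)\le k^2\Psi_0(s,Y)$ for integers $k$, it suffices to consider $|s|\ge1$. We may take $|S|=\lceil\delta n\rceil$. Suppose that $Y,S,m,s^*$ satisfy the hypotheses, that $1\le|s^*|\le e^{c_*n}$, and that $\Psi_0(s^*,Y)\le\alpha n$. We shall choose $\alpha$ small and then $c_*$ small. Constants $C$ below do not depend on them.

Discard the exceptional events of Lemma \ref{incomp} for $\W$ and $\W^T$. For each $l$ there are then at least $\delta_0n/2$ indices with $|y_i^l|\ge\delta_0$ and $|Y_i|^2\le4/\delta_0$. Choose $I$, $|I|=d$, containing $S$ and $\lceil\delta_0n/2\rceil$ such indices for each $l$. By \eqref{psi}, there are constants $s_0,c_1\in(0,1)$ such that $\Psi_j(s,Y)\ge4c_1n|s|^2$ for $j\in J$ and $|s|\le s_0$.

Let $D$ be the least of $|s^*|$ and of all values $|s|\ge s_0$ for which $\Psi_j(s,Y)\le4\alpha n$ for some $j\in J$. Then
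\[\Psi_j(s,Y)\ge4n\min(c_1|s|^2,\alpha)\qquad(j\in J,\ |s|\le D).\]
Choose $\eps\in2^{\mathbb Z}$ with $\alpha\le\eps D<2\alpha$. Let $U$ be the set of all $Y'$ obtained by adding to $y^1$ an element of $\eps\mathcal K(\W)$ and, if $r=2$, to $y^2$ an element of $\eps\mathcal K(\W^T)$. Replacing $Y$ by $Y'$ changes each $\Psi_j(s,\cdot)^{1/2}$, $j\in J\cup\{0\}$, by at most $3K\eps|s|\sqrt n$. Thus, for small $\alpha$, every $Y'\in U$ has two properties.

(i) It satisfies \eqref{unstr}.

(ii) $\Psi_j(s,Y')\le16\alpha n$ for some $j\in J\cup\{0\}$ and some $s\in\alpha\mathbb Z^r$ with $|s|\le2e^{c_*n}$ and $|s_l|\ge s_0/4$ for some $l$. If $j=0$, then $l=m$.

For (ii), round the point $s$ at which $D$ is attained. Both properties depend only on $Y'_I$. Let $V$ be the non-random set of all $Y_I'$ which have them.

For $|a|\ge c$ and any real $a'$ we have $\E_g\exp(-c\sin^2(ag+a')/\alpha)\le C\sqrt\alpha$. For $j\in J$, condition $H_{ji}$ on $|H^l_{ji}|\ge c$ and use \eqref{psi} and Jensen's inequality. For all $j,s$ as in (ii) we obtain
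\[\int e^{-\Psi_j(s,Y')/\alpha}\,d\gamma(Y')\le(C\sqrt\alpha)^{\delta n}.\]
Markov's inequality and a union bound over $j,s$ give $\gamma(V)\le C^n\alpha^{\delta n/2}$.

Next, \eqref{body} gives $\gamma(U)\ge C^{-n}\eps^{rn}$, because $U$ lies in a ball of radius $C\sqrt n$. The distances in the hypothesis are at most $\sqrt n/D\le\eps n$. Hence $|\mathcal WY'-b'|\le C\eps n$ throughout $U$, for some $b'$ in a non-random net of size $C^n$ in $\prod_l\R b^l$. Consequently
\[1\le C^n\eps^{-rn}\int\Ind\{Y'_I\in V\}\exp\big(-|\mathcal WY'-b'|^2/(2\eps^2n)\big)\,d\gamma(Y').\]
If $c_*$ is small in terms of $\alpha$, Lemma \ref{first} applies. It bounds the expectation of the right side by $C^n\gamma(V)$. There are at most $C^n$ choices of $I,S,m,\eps,b'$. So the event under consideration has probability at most $C^n\alpha^{\delta n/2}$, which is at most $e^{-n}$ for small $\alpha$.
\end{proof}

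\subsection{Quadratic forms}\label{quad}
Consider a matrix of order $n+1$ satisfying {\bf(AC)}, written as
\begin{equation}\label{block}
\W=\begin{pmatrix}\B&w\\u^T&a\end{pmatrix},\qquad
\G=\B^{-1},\quad y=\G w,\quad y'=\G^Tu,\quad F=u^T\G w-a.
\end{equation}
Let $\sigma_1\ge\sigma_2\ge\dots$ be the singular values of $\G$. Put
\[\sigma=\|\G\|_2,\qquad\tau^2=\sum_{k>3}\sigma_k^2,\qquad R=1+\sigma_1/\sqrt n.\]
On $\mathcal E(\B)$, at least $n/2$ of the $\sigma_k$ exceed $c/\sqrt n$. In particular, $\sigma\ge\tau\ge c$.

Take two independent copies of each $Z_{n+1,j}$. If they are within distance $K$, choose between them by a fair sign $\xi_j$; otherwise keep the first. This preserves the law. Conditionally on the copies,
\[u=\bar u+\xi\circ p,\qquad w=\bar w+\xi\circ q,\qquad|(p_j,q_j)|\le K.\]
In the symmetric case $\bar u=\bar w$ and $p=q$. Split $[n]$ into halves $J_1,J_2$. By \eqref{psi}, with probability $1-Ce^{-cn}$ each of $p,q$ has at least $\delta n$ coordinates of modulus at least $\delta$ in each half, where $\delta=\delta(K)>0$. Fix such $\bar u,\bar w,p,q$. They are independent of $\B$.

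Call a pair $(z,z')$ \emph{regular} if, for $m=1,2$,
\[\sum_{j\in J_m}\sin^2\big(tp_j(\G z)_j+tq_j(\G^Tz')_j\big)\ge c\min\big(t^2|\G z|^2+t^2|\G^Tz'|^2,\ n\big)\]
whenever $|t|(|\G z|+|\G^Tz'|)\le e^{cn}$. In the symmetric case we only use pairs with $z=z'$ or $z=0$. By Lemma \ref{struct}, each fixed pair is regular on $\mathcal E(\B)$ outside an event of probability $Ce^{-cn}$. To see this, normalize $\G z$ and $\G^Tz'$ and absorb their norms into $s$. If one of them vanishes, use any non-zero $b^l$ and take $s_l=0$.

Let $\xi'$ be an independent copy of $\xi$, and let $\zeta$ equal $\xi-\xi'$ on $J_1$ and zero on $J_2$. Call $\B$ \emph{good} if $\mathcal E(\B)$ holds and the four pairs
\[(w,u),\qquad(\bar w,\bar u),\qquad(\zeta\circ q,\zeta\circ p),\qquad(0,g)\]
are regular with conditional probability at least $1-e^{-cn}$. By Markov's inequality, $\Pb(\mathcal E(\B),\ \B\text{ is not good})\le Ce^{-cn}$. In the next three lemmas $\B$ is a fixed good matrix.

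As a function of the signs,
\begin{equation}\label{poly2}
F=\text{const}+\sum_j\xi_j\big(p_j(\G\bar w)_j+q_j(\G^T\bar u)_j\big)+\sum_{j<k}A_{jk}\xi_j\xi_k,
\end{equation}
where $\A$ is symmetric with zero diagonal and $\|\A\|_2\le C\sigma$.

\begin{lemma}\label{four}
For $|t|\sigma\le e^{cn}$ and every real affine function $\ell(\xi)$,
\[|\E e^{i(tF+\ell)}|\le C\min\{1,(|t|\sigma)^{-1/2},(|t|\tau)^{-2},|t|^{-10}\}+Ce^{-cn}.\]
\end{lemma}
\begin{proof}
Put $z=\zeta\circ q$ and $z'=\zeta\circ p$. Apply the Cauchy--Schwarz inequality in $\xi_{J_2}$, and then regularity together with $|\cos x|\le e^{-\frac12\sin^2x}$. This gives
\[|\E e^{i(tF+\ell)}|^2\le\E\prod_{j\in J_2}\big|\cos\big(tp_j(\G z)_j+tq_j(\G^Tz')_j\big)\big|\le\E e^{-ct^2|\G z|^2}+Ce^{-cn}.\]
By the Gaussian identity and regularity of $(0,g)$,
\[\E e^{-ct^2|\G z|^2}=\E\prod_{j\in J_1}\cos^2\big(\sqrt{2c}\,tq_j(\G^Tg)_j\big)\le\E e^{-c't^2|\G^Tg|^2}+Ce^{-cn}.\]
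The last expectation is $\prod_k(1+2c't^2\sigma_k^2)^{-1/2}$. The product $\prod_k(1+2c't^2\sigma_k^2)$ is at least $ct^2\sigma^2$ and at least $(1+ct^2/n)^{n/2}$. It is also at least $c(t\tau)^8$, since the fourth elementary symmetric function of the $\sigma_k^2$ is at least $\tau^8/24$. The lemma follows.
\end{proof}

Below we assume $e^{-c_3n}\le\eps\le1/2$. The constant $c_3$ is so small that all errors $e^{-cn}$ above are at most $\eps$, and that $n^2\eps^{-2}\le e^{cn}$.

\begin{lemma}\label{weak}
We have $\Pb(|F|\le\eps\sqrt{1+|y'|^2})\le C\eps^{1/5}$.
\end{lemma}
\begin{proof}
Put $\Lambda=\sigma+|\G\bar w|+|\G^T\bar u|$ and $\eta=\eps^{4/5}$. Since $\E(1+|y'|^2)\le C\Lambda^2$, Chebyshev's inequality reduces the claim to $\Pb(|F|\le\eta\Lambda)\le C\eta^{1/4}$.

If $\sigma\ge\eta^{1/2}\Lambda$, Lemmas \ref{four} and \ref{ess} give the bound $C(\eta\Lambda/\sigma)^{1/2}+C\eps$, which suffices. Otherwise the quadratic part of \eqref{poly2} exceeds $\eta^{1/3}\Lambda$ in modulus with probability at most $C\eta^{1/3}$. In this case regularity of $(\bar w,\bar u)$ bounds the characteristic function of the linear part by $e^{-ct^2\Lambda^2}+e^{-cn}$ for $|t|\Lambda\le1/\eta$. By Lemma \ref{ess}, the linear part lies in a given interval of length $4\eta^{1/3}\Lambda$ with probability at most $C\eta^{1/3}$.
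\end{proof}

In the next proof a weight removes the critical points of $F$, and we average over a block of signs whose size depends on the frequency. Blocks of this kind were used by Berkowitz \cite{Ber}.

\begin{lemma}\label{strong}
Fix $C_1\ge1$. If $R\le1/\eps$, then
\[\Pb\big(|F|\le C_1\eps\sqrt n,\ \ |y|,|y'|\in[\sqrt n/C_1,C_1\sqrt n]\big)\le C\eps R^{1/2}.\]
\end{lemma}
\begin{proof}
We may assume that the event is non-empty. Then $|y|+|y'|\le Cn/\eps$ for all $\xi$. Put
\[\chi=(1-e^{-|y|^2/n})^4,\qquad f(t)=|\E\chi e^{itF}|.\]
The weight $\chi$ is a fixed linear combination of the functions $\E_ge^{i\sqrt{2m/n}\langle g,y\rangle}$, $0\le m\le4$. Hence $f$ obeys the bound of Lemma \ref{four}. By Lemma \ref{ess} it suffices to prove
\begin{equation}\label{goal}
\int_0^{1/(\eps\sqrt n)}f(t)\,dt\le C\sqrt{R/n}.
\end{equation}
The error term of Lemma \ref{four} contributes at most $C/\sqrt n$, and we omit it.

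If $\tau\ge\sqrt n$, the integral is at most $C/\tau$. If $R\ge n^{1/4}$, it is at most $C\sigma^{-1/2}\le C\sqrt{R/n}$. So assume that $\tau<\sqrt n$ and $R<n^{1/4}$. Put $\bar\sigma=R\sqrt n$, so that $\sigma\le2\bar\sigma$.

By Lemma \ref{four}, the ranges $t\ge n^{1/10}$ and $t\ge\bar\sigma/\tau^2$ contribute at most $C/\sqrt n$. The range $t\le R^2/\sqrt n$ contributes at most $C\sqrt{R/n}$: use $f\le C(t\sigma)^{-1/2}$ if $R\ge2$, and $f\le1$ otherwise. For all remaining $t$ we shall show that
\begin{equation}\label{decay}
f(t)\le C\theta^{-2},\qquad\theta:=t\sqrt n/R\ge1.
\end{equation}
Integration over $t\ge R^2/\sqrt n$ then gives \eqref{goal}.

Let $S\subset[n]$ contain each index independently with probability
\[\mu=\frac{c_4}{t\bar\sigma}=\frac{c_4}{\theta R^2},\]
where $c_4$ is a small constant. Let $\A_S$ be the principal submatrix of $\A$ on $S$, and let $\G_S$ consist of the columns of $\G$ in $S$. With probability at least $1/2$,
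\begin{equation}\label{goodS}
t\|\A_S\|_2\le Cc_4,\qquad\|\G_S\|_2^2\le Cc_4n/\theta.
\end{equation}
Fix such an $S$ and the signs outside $S$. Write $\E'$ for expectation over $\xi_S$. Let $D_j$ be the partial derivative of the multilinear polynomial \eqref{poly2} in $\xi_j$. Let $y^0$ and $D_j^0$ be the values of $y$ and $D_j$ at $\xi_S=0$.

If $|y^0|^2\le n\theta^{-1/2}$, then \eqref{goodS} and the Khintchine--Kahane inequality give
\[\E'\chi\le n^{-4}\E'|y|^8\le C\theta^{-2}.\]
Otherwise apply Lemma \ref{blk} to $tF+\sqrt{2m/n}\langle g,y\rangle$, as a polynomial in $\xi_S$. Its linear coefficients are $tD_j^0+\sqrt{2m/n}\,q_j(\G^Tg)_j$. Averaging over $g$, and using \eqref{goodS} and \eqref{mgf}, we get
\begin{align*}
|\E'\chi e^{itF}|&\le C\exp\Big(-c\sum_{j\in S}\sin^2(2tD_j^0)\Big)\E_ge^{C|\G_S^Tg|^2/n}\\
&\le C\exp\Big(-c\sum_{j\in S}\sin^2(2tD_j^0)\Big).
\end{align*}
With probability at least $1/2$ over $\xi_S$ we have both $t|\A_S\xi_S|\le1$ and $|y-y^0|\le|y^0|/2$. Since $D_j=D_j^0+(\A_S\xi_S)_j$ on $S$, it follows that
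\[|\E'\chi e^{itF}|\le C\,\E'\,\Ind\{4|y|^2\ge n\theta^{-1/2}\}\exp\Big(-c\sum_{j\in S}\sin^2(2tD_j)\Big).\]
Now average over the other signs and over $S$. Dropping the condition \eqref{goodS} costs a factor of two. The vectors $y$ and $(D_j)$ do not depend on $S$, so
\begin{equation}\label{avg}
f(t)\le C\theta^{-2}+C\,\E\,\Ind\{4|y|^2\ge n\theta^{-1/2}\}\exp\Big(-c\mu\sum_{j=1}^n\sin^2(2tD_j)\Big).
\end{equation}

We have $D_j=p_jy_j+q_jy_j'-2\xi_jp_jq_jG_{jj}$. Split off the first three terms of the singular value decomposition of $\G$. The diagonal of $\G$ is then the sum of a vector of $\ell^1$ norm at most $3\sigma_1$ and a vector of $\ell^2$ norm at most $\tau$. As $t\le\bar\sigma/\tau^2$,
\[\mu\sum_j\min(t^2G_{jj}^2,1)\le C\mu(t\sigma_1+t^2\tau^2)\le C.\]
So, if $(w,u)$ is regular and $4|y|^2\ge n\theta^{-1/2}$, then
\[\mu\sum_j\sin^2(2tD_j)\ge c\min\big(\theta^{1/2},n/(\theta R^2)\big)-C\ge c\theta^{1/4}-C.\]
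Here we used $\theta\le n^{0.6}$ and $\theta R^2\le n^{0.85}$. The pair $(w,u)$ fails to be regular with probability at most $e^{-cn}\le C\theta^{-2}$. Thus \eqref{avg} implies \eqref{decay}.
\end{proof}

\subsection{Completion of the proof}
\begin{proof}[Proof of Theorem \ref{gen}]
Let $\W$ have order $n+1$. Suppose that $\mathcal E(\W)$ holds and that $\lambda:=s_{n+1}(\W)\le\eps n^{-1/2}$. Take unit vectors with $\W v=\lambda v'$ and $\W^Tv'=\lambda v$.

Apply Lemma \ref{struct} with $b^l=0$, all $p_i^l=1$, $\delta=1/10$, and $s$ a coordinate vector. Outside an event of probability $Ce^{-cn}$, at most a tenth of the coordinates of $v$, and at most a tenth of those of $v'$, are below $c/\sqrt n$ in modulus. (This is no-gaps delocalization, cf.\ \cite{RV16}.) Hence at least $n/2$ indices $i$ satisfy
\[c\le\sqrt n|v_i|\le4,\qquad c\le\sqrt n|v_i'|\le4.\]
Move such an index to the last place and use \eqref{block}. Let $\tilde v,\tilde v'$ be $v,v'$ with that coordinate deleted. Then
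\begin{equation}\label{ids}
v_iy=\lambda\G\tilde v'-\tilde v,\qquad
v_i'y'=\lambda\G^T\tilde v-\tilde v',\qquad
v_iF=\lambda(\langle y',\tilde v'\rangle-v_i').
\end{equation}
Thus $|F|\le C\eps\sqrt{1+|y'|^2}$. If $\sigma_1\le\sqrt n/(2\eps)$, then also $|y|$ and $|y'|$ lie between $c\sqrt n$ and $C\sqrt n$, and $|F|\le C\eps\sqrt n$.

By interlacing, $\mathcal E(\W)$ implies the event $\mathcal E'(\B)$ defined with the parameters $2T,2\kappa$. Take $2\kappa\le\kappa_0$. Use Lemma \ref{strong} if $\sigma_1\le\sqrt n/(2\eps)$, and Lemma \ref{weak} otherwise. Summing over $i$ and dividing by $n/2$, we obtain, for $e^{-cn}\le\eps\le c$,
\begin{equation}\label{rec}
\Pb(s_{n+1}(\W)\le\eps n^{-1/2},\ \mathcal E(\W))\le C\eps+C\eps\max_i\E\min(R_i,1/\eps)^{0.85}\,\Ind\{\mathcal E'(\B_i)\}.
\end{equation}
Here $\B_i$ is $\W$ with row and column $i$ deleted, and $R_i=1+\|\B_i^{-1}\|/\sqrt n$.

Let $\mathcal S(\beta)$ be the following assertion: for some $\kappa(K)>0$ and every $T$, the probability in Theorem \ref{gen} is at most $C\eps^\beta$ whenever $\eps\ge e^{-cn}$. The assertion $\mathcal S(0)$ is trivial. If $\mathcal S(\beta)$ holds and $\kappa$ is halved, then $\Pb(R_i\ge x,\mathcal E'(\B_i))\le Cx^{-\beta}$ for $1\le x\le e^{cn}$. For $\beta\ne0.85$, the expectation in \eqref{rec} is therefore at most $C\eps^{-\max(0.85-\beta,0)}$. So $\mathcal S(\beta)$ implies $\mathcal S(\min(\beta+0.15,1))$. Seven steps give $\mathcal S(1)$. Smaller $\eps$ are covered by monotonicity.
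\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Form $Z_{jk}$ from $\X$. Then $\E\langle\theta,\widetilde Z_{jk}\rangle^2\ge2(1-|\rho|)|\theta|^2$ in the elliptic case. If $\rho=1$, then $\X$ is symmetric and this expectation is $2\theta^2$. Also
\[\E|\widetilde Z_{jk}|^2\Ind\{|\widetilde Z_{jk}|>t\}\le8\,\E|Z_{jk}|^2\Ind\{|Z_{jk}|>t/2\},\]
which tends to zero uniformly by {\bf(UI)}. Hence {\bf(AC)} holds for $\X$ and for $\W$.

Write $\X=\X_1+\X_2$, with $\X_1$ upper triangular and $\X_2$ strictly lower triangular. Each has independent entries. Put $d(\A)=\det(\I+3\A^T\A/(Tn))$. For positive semidefinite matrices, $\det(\I+\A+\A')\le\det(\I+\A)\det(\I+\A')$. Therefore
\[\det(\I+\W^T\W/(Tn))\le d(\X_1)\,d(\X_2)\,d(\M).\]
Hadamard's inequality gives $\E d(\X_m)\le e^{3n/T}$ and $d(\M)\le e^{3K^2n/T}$. For large $T$, Markov's inequality shows that $\mathcal E(\W)$ fails with probability at most $2e^{-\kappa n/6}$. Now apply Theorem \ref{gen}.
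\end{proof}

\section{Large and complex shifts}
We now prove Theorem \ref{large}. We combine a level set argument going back to \cite{Hal,KKS} with the pigeonholing of scales used in \cite{TV}. As before, principal submatrices may be assumed invertible. Inequality \eqref{c2} remains valid for $\W=\X+\M$, since $\M y$ can be absorbed in $b$.

Put $\ell=k\log L$. We allow $\ell\le2n^{1/100}$, so that we can pass to minors. All scales $\eps$ below lie in $[e^{-C\ell},L^{-4}]$.

By a \emph{row} we mean a vector $h\in\R^N$ made of independent blocks $h_i$. Each block is distributed as some $H_{jm}$, or as one coordinate of it, and at most one block is identically zero. For $y\in\C^N$ with corresponding blocks $y_i$, put
\[\Psi(s,y)=\sum_i\E\big(1-\cos\langle h_i,\operatorname{Re}(\bar sy_i)\rangle\big),\qquad
\varphi(\mu,\eps,y)=\E_se^{-\mu\Psi(s,y)}.\]
Here $s\in\C$ has independent $N(0,\eps^{-2})$ real and imaginary parts, and $0<\mu\le1$. The function $\varphi$ increases with $\eps$, since $e^{-\mu\Psi}$ is a compound Poisson characteristic function. For $|y|\le2$ we have $\varphi\ge c\eps^2$. If $h^\mu$ is obtained from $h$ by keeping each block independently with probability $\mu$, then
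\begin{equation}\label{thin}
\varphi(2\mu,\eps,y)\le\E e^{-|h^\mu\cdot y|^2/2\eps^2}\le\varphi(\mu,\eps,y).
\end{equation}

\begin{lemma}\label{count}
Let $n/2\le N\le2n$ and $n^{-1/10}\le\nu\le1$. Let $\varphi_1,\dots,\varphi_N$ correspond to $N$ rows in $\R^N$. If $\mathcal N$ is an $(\eps/\sqrt\nu)$-separated subset of the ball of radius $2$ in $\C^N$, then
\[\sum_{y\in\mathcal N}\prod_{j=1}^N\varphi_j(\nu,\eps,y)\le C^n.\]
\end{lemma}
\begin{proof}
If $|x-y|\le\eps/(2\sqrt\nu)$, then $\frac\nu2\Psi_j(s,x)\le\nu\Psi_j(s,y)+K^2\eps^2|s|^2$. Hence $\varphi_j(\nu/2,\eps,x)\ge c\varphi_j(\nu,\eps,y)$. Integrate over $x$ with independent $N(0,1/n)$ real and imaginary coordinates. The balls just described are disjoint, and each has measure at least $c^n(\eps^2/\nu)^N$. By \eqref{thin}, the sum is at most
\[C^n(\nu/\eps^2)^N\,\E\det(\I+\HH\HH^T/(n\eps^2))^{-1},\]
where $\HH$ has independent rows $h_j^{\nu/4}$.

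The determinant is at least $\prod_j(1+d_j^2/(n\eps^2))$, where $d_j$ is the distance from row $j$ to the span of the preceding rows. If $m=N-j+1\ge\sqrt n$, Lemma \ref{proj} gives $d_j^2\ge c\nu m$ except with conditional probability $Ce^{-c\nu m}\le\eps^2$. The reciprocal of the $j$th factor thus has conditional expectation at most $Cn\eps^2/(\nu m)$. Multiply these bounds and use $(\nu/\eps^2)^{\sqrt n}\le2^n$.
\end{proof}

\begin{lemma}\label{avoid}
Fix $b\in\C^n$. Let $\mathcal F$ be a non-random set of unit vectors in $\C^n$ which can be covered by $n^{9kn}$ balls of radius $L^{-10^4k}$. Then
\[\Pb(\|\W\|\le L,\ \W y\in\C b\text{ for some }y\in\mathcal F)\le Ce^{-cn}.\]
\end{lemma}
\begin{proof}
At each scale $\eps$ we replace $\W y\in\C b$ by a point $b'$ of an $(\eps/2)$-net of the disc of radius $L$ in $\C b$. This net has at most $e^{C\ell}$ points.

Call $y$ \emph{spread} if it has at least $n^{0.9}$ coordinates of modulus at least $L^{-3}$. The other unit vectors have a $3L^{-2}$-net of size $e^{o(n)}$. The proof of \eqref{one} applies to complex vectors, and excludes all of these except with probability $Ce^{-cn}$.

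Let $\varphi_j,\Psi_j$ correspond to the row $(H^1_{ji})_{i\le n}$. Put $\mu=n^{-1/50}$, $\nu=n^{-1/10}$ and $\Pi(\eps,y)=\prod_j\varphi_j(\mu,\eps,y)$. Apply \eqref{c2} with a random set $I$ of density $\mu$. By Jensen's inequality and \eqref{thin}, the logarithm of its right side has mean at most $(1-\mu)\log\Pi(\eps,y)$. Since $\Pi\ge(c\eps^2)^n$ and $\mu\ell\le1$, for unit $y$ we get
\begin{equation}\label{prob}
\Pb(|\W y-b'|\le\eps)\le2\Pi(\eps,y)^{1-\mu}\le C^n\Pi(\eps,y).
\end{equation}

Next we show that, for spread $y$,
\begin{equation}\label{gain}
\varphi_j(\mu,\eps,y)\le Cn^{-1/100}\varphi_j(\nu,\eps,y).
\end{equation}
Let $t=n^{1/25}$ and $U=\{s:\Psi_j(s,y)\le t\}$. As $e^{-\mu t}=o(\eps^2)$, we have $\varphi_j(\mu,\eps,y)\le2\Pb(s\in U)$. By \eqref{psi}, the average of $\Psi_j(\cdot,y)$ over the disc $|s|\le L^4$ is at least $cn^{0.9}$. By continuity, the disc contains points $s_i$ with $\Psi_j(s_i,y)^{1/2}=3i\sqrt t$ for $1\le i\le n^{1/100}$. The triangle inequality shows that the sets $U+s_i$ are disjoint and that $\nu\Psi_j\le1$ on them. By \eqref{shift}, each has probability at least $e^{-1/2}\Pb(s\in U)$. This proves \eqref{gain}.

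Put $\eps_m=L^{-4m}$ and $m_*=\lceil2000k\rceil+1$. For $1\le m<m_*$ consider the spread unit vectors with
\[\Pi(\eps_{m+1},y)\ge n^{-n/200}\Pi(\eps_m,y).\]
Let $\mathcal N$ be a maximal $(\eps_{m+1}/\sqrt\nu)$-separated subset of them. Note that $L\eps_{m+1}/\sqrt\nu\le\eps_m/2$. By \eqref{prob}, \eqref{gain} and Lemma \ref{count}, the probability that $\|\W\|\le L$ and one of these vectors satisfies $\W y\in\C b$ is at most
\[C^n\sum_{y\in\mathcal N}\Pi(\eps_m,y)\le C^nn^{n/200-n/100}\sum_{y\in\mathcal N}\prod_j\varphi_j(\nu,\eps_{m+1},y)\le C^nn^{-n/200}.\]
Every remaining spread vector satisfies $\Pi(\eps_{m_*},y)\le n^{-10kn}$. Those which lie in $\mathcal F$ contain a $2L^{-10^4k}$-net with at most $n^{9kn}$ points. Apply \eqref{prob} at scale $\eps_{m_*}$ to this net.
\end{proof}

\begin{proof}[Proof of Theorem \ref{large}]
Let $\W$ have order $n+1$ and use \eqref{block}, with complex entries and ordinary transposes. Put $\eps=L^{-(10^4+1)k}$ and $k'=2k+2$. We claim that
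\begin{equation}\label{Fsmall}
\Pb(|F|\le\eps^4\sigma_1,\ \|\B\|\le L)^2\le Cn^{-k'}.
\end{equation}
Let $J\subset[n]$ be a random set of density $\mu=n^{-1/50}$. We may discard the event $|J|>2\mu n$. Resample the pairs $(u_j,w_j)$, $j\in J$, and let $z'$ and $z$ be the resulting changes in $u$ and $w$. By the Cauchy--Schwarz inequality, the left side of \eqref{Fsmall} is at most the probability that $\|\B\|\le L$ and
\begin{equation}\label{lin}
\Big|\sum_{j\notin J}\big(u_j(\G z)_j+w_j(\G^Tz')_j\big)-a'\Big|\le2\eps^4\sigma_1,
\end{equation}
where $a'$ does not depend on the pairs outside $J$.

Let $\lambda=\max(|\G z|,|\G^Tz'|)$. When $\lambda>0$, put $Y=(\G z,\G^Tz')/\lambda$, keeping only one column if $r=1$. Let $\varphi$ correspond to the row $(H_{n+1,j})_{j\notin J}$. By \eqref{cf}, the sum in \eqref{lin} lies in a given disc of radius $\eps\lambda$ with conditional probability at most $2\varphi(1,\eps,Y_{J^c})$.

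Apply Lemma \ref{count} to $N=r|J^c|$ copies of this row, and cover the coordinates in $J$ trivially. The set of all $Y$ with $|Y|\le2$ and $\varphi(1,\eps,Y_{J^c})\ge n^{-k'}$ is then covered by
\[C^nn^{2k'n}(C/\eps)^{4|J|}\le n^{9kn}\]
balls of radius $2\eps$. The same is true of its projections onto the columns. One column of our $Y$ is a unit vector. So Lemma \ref{avoid}, applied to $\B$ and $\B^T$, gives $\varphi(1,\eps,Y_{J^c})<n^{-k'}$ outside an event of probability $Ce^{-cn}$.

It remains to bound $\lambda$ from below. We have $|g|\le2\sqrt n$ and $|\G^Tg|\ge\eps\sigma_1$ except with probability $C\eps$. Put $x=\G^Tg/|\G^Tg|$. The coordinates of $z$ are independent. Averaging over $J$ as well, we get $\Pb_z(|z\cdot x|\le\eps)\le2\varphi'(\mu,\eps,x)$, where $\varphi'$ corresponds to the row $(H^1_{j,n+1})_{j\le n}$. Lemma \ref{count} with $\nu=\mu$, followed by Lemma \ref{avoid}, shows that $\varphi'(\mu,\eps,x)<n^{-k'}$ outside an event of probability $Ce^{-cn}$. Hence, except with probability $Cn^{-k'}$,
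\[\lambda\ge|g\cdot\G z|/|g|\ge\eps^2\sigma_1/(2\sqrt n).\]
In that case $2\eps^4\sigma_1\le\eps\lambda$. This proves \eqref{Fsmall}.

Finally, suppose that $\|\W\|\le L$ and $|\W v|\le\eps^5$ for a unit vector $v$. Choose $i$ with $|v_i|^2\ge1/(n+1)$. The calculation leading to \eqref{ids} gives $|v_iF|\le|\W v|\sqrt{1+|y'|^2}$. Since $|y'|\le L\sigma_1$ and $\sigma_1\ge1/L$, we obtain $|F|\le\eps^4\sigma_1$. A union bound over $i$ and \eqref{Fsmall} prove the theorem with $C_0=10^5$.
\end{proof}

\section{Applications}
In the first two corollaries we assume {\bf(C0)}, {\bf(UI)} and $-1<\rho\le1$.

\begin{corollary}\label{poly}
Let $\M$ be complex with $\|\M\|\le Kn^Q$, $Q\ge0$, and let $\M=\M^T$ if $\rho=1$. For every $A\ge1$,
\[\Pb\big(s_n(\X+\M)\le n^{-C_0A(A+Q+1)}\big)\le Cn^{-A}.\]
\end{corollary}
\begin{proof}
Apply Theorem \ref{large} with $k=A$ and $L=n^{A+Q+1}$. Note that $\Pb(\|\X\|>L/2)\le4n^2/L^2$.
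\end{proof}

\begin{corollary}
For real $x$ with $|x|\le K$, the probability that $n^{-1/2}\X$ has an eigenvalue within distance $\eps/n$ of $x$ is at most $C\eps+Ce^{-cn}$.
\end{corollary}
\begin{proof}
Apply Theorem \ref{main} with $\M=-x\sqrt n\,\I$.
\end{proof}

\begin{corollary}
Let $\W$ be the adjacency matrix of a random graph whose edges are independent, with probabilities in $[p,1-p]$ for a fixed $p>0$. Then $\Pb(s_n(\W)\le\eps n^{-1/2})\le C\eps+Ce^{-cn}$.
\end{corollary}
\begin{proof}
Condition {\bf(AC)} holds. Since $\|\W\|_2\le n$, the event $\mathcal E(\W)$ always holds for $T=1/\kappa$.
\end{proof}

The case $\eps=0$ of the last corollary was proved in \cite{LYY}.

\section{Appendix}
\begin{lemma}\label{proj}
Let $h$ consist of independent centered blocks of norm at most $K$. Let $\PP$ be an orthogonal projection and put $v=\E|\PP h|^2$. Then $\Pb(|\PP h|^2\le v/4)\le Ce^{-cv}$.
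\end{lemma}
\begin{proof}
Talagrand's inequality \cite{Tal} gives $\Pb(|f(h)-\E f(h)|\ge t)\le Ce^{-ct^2/K^2}$ for every convex $1$-Lipschitz function $f$. Take $f(h)=|\PP h|$. Its variance is then bounded, so $\E f(h)\ge\sqrt v-C$. The claim follows.
\end{proof}

\begin{lemma}\label{ess}
For real random variables $F$ and $\chi$ with $0\le\chi\le1$, and for $\delta>0$,
\[\E\chi\Ind\{|F|\le\delta\}\le C\delta\int_0^{1/\delta}|\E\chi e^{itF}|\,dt.\]
\end{lemma}
\begin{proof}
This is Esseen's argument. Majorize the indicator of $[-1,1]$ by a multiple of $(\sin(x/2)/x)^2$. The Fourier transform of this function is bounded and supported in $[-1,1]$.
\end{proof}

If $\|\A\|_2\le1/2$ and $\xi$ is a vector of independent signs, the Gaussian identity gives
\begin{equation}\label{mgf}
\E e^{|\A\xi|^2}\le\E e^{|\A g|^2}=\det(\I-2\A^T\A)^{-1/2}\le2.
\end{equation}

\begin{lemma}\label{blk}
Let $P(\xi)=a+\sum_jb_j\xi_j+\sum_{j<k}A_{jk}\xi_j\xi_k$ be a real polynomial, where $\A$ is symmetric with zero diagonal and $\|\A\|_2\le1/4$. Then
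\[|\E e^{iP(\xi)}|\le2\exp\Big(-c\sum_j\sin^2(2b_j)\Big).\]
\end{lemma}
\begin{proof}
Let $\xi'$ be an independent copy of $\xi$, and let $U=\{j:\xi_j'=-\xi_j\}$. Let $\hat\xi$ be $\xi$ with its coordinates in $U$ replaced by zero. Then
\[P(\xi)-P(\xi')=2\sum_{j\in U}\xi_j\big(b_j+(\A\hat\xi)_j\big).\]
Averaging first over $\xi_U$, we get
\[|\E e^{iP}|^2\le\E\prod_{j\in U}\big|\cos\big(2b_j+2(\A\hat\xi)_j\big)\big|
\le\E\exp\Big(-\frac14\sum_{j\in U}\sin^2(2b_j)+2|\A\hat\xi|^2\Big).\]
Apply \eqref{mgf} conditionally on $U$. Then average over $U$, which is a uniformly random subset.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Ber} R. Berkowitz, A local limit theorem for cliques in $G(n,p)$, arXiv:1811.03527.
\bibitem{CO} A. Campbell, S. O'Rourke, Spectrum of heavy-tailed elliptic random matrices, arXiv:2010.01261.
\bibitem{CJMS1} M. Campos, M. Jenssen, M. Michelen, J. Sahasrabudhe, The singularity probability of a random symmetric matrix is exponentially small, J. Amer. Math. Soc. 38 (2025).
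\bibitem{CJMS2} M. Campos, M. Jenssen, M. Michelen, J. Sahasrabudhe, The least singular value of a random symmetric matrix, arXiv:2203.06141.
\bibitem{Ed} A. Edelman, Eigenvalues and condition numbers of random matrices, SIAM J. Matrix Anal. Appl. 9 (1988).
\bibitem{G} F. G\"otze, Asymptotic expansions for bivariate von Mises functionals, Z. Wahrsch. Verw. Gebiete 50 (1979).
\bibitem{GNT} F. G\"otze, A. Naumov, A. Tikhomirov, On minimal singular values of random matrices with correlated entries, arXiv:1309.5711.
\bibitem{Hal} G. Hal\'asz, Estimates for the concentration function of combinatorial number theory and probability, Period. Math. Hungar. 8 (1977).
\bibitem{Jain} V. Jain, Quantitative invertibility of random matrices: a combinatorial perspective, Discrete Anal. (2021).
\bibitem{JSS} V. Jain, A. Sah, M. Sawhney, On the smoothed analysis of the smallest singular value with discrete noise, arXiv:2009.01699.
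\bibitem{KKS} J. Kahn, J. Koml\'os, E. Szemer\'edi, On the probability that a random $\pm1$-matrix is singular, J. Amer. Math. Soc. 8 (1995).
\bibitem{LYY} H. Liang, K. Yu, T. Yu, Exponential singularity and rank bounds for random symmetric matrices, arXiv:2610.39424.
\bibitem{LTV} G. Livshyts, K. Tikhomirov, R. Vershynin, The smallest singular value of inhomogeneous square random matrices, Ann. Probab. 49 (2021).
\bibitem{Ng} H. Nguyen, On the least singular value of random symmetric matrices, Electron. J. Probab. 17 (2012), no. 53.
\bibitem{NO} H. Nguyen, S. O'Rourke, The elliptic law, arXiv:1208.5883.
\bibitem{RT} E. Rebrova, K. Tikhomirov, Coverings of random ellipsoids, and invertibility of matrices with i.i.d.\ heavy-tailed entries, arXiv:1508.06690.
\bibitem{RV} M. Rudelson, R. Vershynin, The Littlewood--Offord problem and invertibility of random matrices, Adv. Math. 218 (2008).
\bibitem{RV16} M. Rudelson, R. Vershynin, No-gaps delocalization for general random matrices, Geom. Funct. Anal. 26 (2016).
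\bibitem{Tal} M. Talagrand, Concentration of measure and isoperimetric inequalities in product spaces, Publ. Math. IH\'ES 81 (1995).
\bibitem{TV} T. Tao, V. Vu, Smooth analysis of the condition number and the least singular value, Math. Comp. 79 (2010).
\bibitem{Tik} K. Tikhomirov, Singularity of random Bernoulli matrices, Ann. of Math. 191 (2020).
\bibitem{V} R. Vershynin, Invertibility of symmetric random matrices, Random Structures Algorithms 44 (2014).
\end{thebibliography}
\end{document}
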